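\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Hy}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}

\begin{document}
\title{Thurston's Lego sets exist, but not uniformly}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Cooper asked whether, for $n\ge 4$, there is a finite set of hyperbolic $n$--simplices such that every closed manifold glued from them with cone angles near $2\pi$ is hyperbolic, and every closed hyperbolic $n$--manifold of injectivity radius above a given bound arises. It is shown that such sets exist. It is also shown that none of them reproduces the hyperbolic metrics with bounded distortion. The second proof uses subgroup separability to place one creased hypersurface, with varying crease angle, in infinitely many closed hyperbolic manifolds.
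\end{abstract}

Cooper \cite[Problem 5.9]{DHM} asked whether closed hyperbolic manifolds can be described by a finite construction kit. Let $\mathcal P$ be a finite set of compact hyperbolic $n$--simplices, called \emph{tiles}, and let $\varepsilon>0$. A \emph{$(\mathcal P,\varepsilon)$--assembly} is a closed connected $n$--manifold obtained by gluing copies of tiles isometrically along their facets, with the cone angle at every codimension two face in $(2\pi-\varepsilon,2\pi+\varepsilon)$. Given $R>0$, the pair $(\mathcal P,\varepsilon)$ is a \emph{Lego set} if every assembly admits a hyperbolic metric, and every closed hyperbolic $n$--manifold of injectivity radius greater than $R$ is homeomorphic to an assembly. Cooper attaches Thurston's name to these sets, notes that they exist for $n\le3$, and asks about $n\ge 4$. The question as posed has a positive answer.

\begin{thm}\label{thm:exist}
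A Lego set exists for every $n\ge3$ and every $R>0$.
\end{thm}

The proof encodes labels in edge lengths and uses them to run a computation, following the work of Berger \cite{Be} and Robinson \cite{Ro} on plane tilings. The resulting assemblies are very large, and their metrics bear no uniform relation to the hyperbolic ones. The expected way to assemble a hyperbolic manifold is quite different: one takes a geodesic triangulation and rounds the edge lengths. A Lego set will therefore be called \emph{uniform} if there is $L$ such that every closed hyperbolic $n$--manifold of injectivity radius greater than $R$ is $L$--bi-Lipschitz homeomorphic to an assembly. Read in this geometric way, the question has a negative answer.

\begin{thm}\label{thm:uniform}
There is no uniform Lego set for any $n\ge4$ and any $R>0$.
\end{thm}

The closest earlier result is due to Gromov and Thurston \cite{GT}, who found closed manifolds of dimension $n\ge4$ with curvature arbitrarily close to $-1$ and no hyperbolic metric. Their examples suggest that a set containing all roundings is too permissive. They do not exclude a carefully chosen set, whose edge lengths may enforce arbitrary matching conditions. To deal with all sets at once, the non-hyperbolic manifold will be cut and pasted from hyperbolic ones along a hypersurface of bounded size.

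Suppose that two manifolds $M$ and $M'$ each contain a co-oriented copy of a hypersurface $\Sigma$. Cut both along $\Sigma$, and glue the positive side in each to the negative side in the other. The component containing the positive side from $M$ is termed the \emph{exchange} of $M$ and $M'$.

\begin{thm}\label{thm:exchange}
Let $n\ge4$ and $R,W>0$. There are a closed connected hyperbolic $(n-1)$--manifold $\Sigma$ and an infinite family of closed hyperbolic $n$--manifolds $M_\theta$ of injectivity radius greater than $R$, with $\pi_1$--injective embeddings $c_\theta\colon\Sigma\times[-W,W]\to M_\theta$, such that the following hold.
\begin{enumerate}
\item The $c_\theta$ are uniformly bi-Lipschitz, and the second coordinate is the signed distance from $c_\theta(\Sigma\times0)$.
\item If $\theta\ne\theta'$, then the fundamental group of the exchange of $M_\theta$ and $M_{\theta'}$ along $\Sigma\times0$ is not that of a closed hyperbolic $n$--manifold.
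\end{enumerate}
\end{thm}

The $M_\theta$ are doubles of pieces of arithmetic manifolds, as in the small systole constructions of Agol \cite{Ag} and Belolipetsky and Thomson \cite{BT}. The exchanges are shown not to be hyperbolic by means of Einstein metrics. The model metric is that of Fine and Premoselli \cite{FP}. The use of separability to widen the tube about a fixed singular locus, and the perturbation argument, follow Hamenst\"adt and J\"ackel \cite{HJ}.


\section{Creased hypersurfaces}\label{sec:crease}

Let $n\ge4$. There is no loss in assuming $R\ge10$. Realise $\Hy^n$ as a hyperboloid for the form
\[q=x_1^2+\dots+x_n^2-\sqrt2\,x_0^2 .\]
Let $\Gamma$ be the principal congruence subgroup of $O^+(q,\Z[\sqrt2])$ at a large odd prime. It is a torsion-free cocompact lattice whose non-trivial elements have translation length greater than $2R$. Put
\[V=\{x_n=0\},\qquad U=\{x_{n-1}=x_n=0\},\qquad B_\theta=\{x_n=x_{n-1}\tan\theta\},\]
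where $\theta\in(\pi/4,\pi/2)$ and $\tan\theta$ is rational. The stabilisers in $\Gamma$ of these subspaces act cocompactly on them. They act on the normal spaces by elements of finite order congruent to the identity, and hence trivially. In particular $C=\Stab_\Gamma(U)$ preserves $V$ and every $B_\theta$. Let $Q=U/C$.

Let $F$ be the finite group generated by the sign changes of $x_1,\dots,x_{n-4}$. It normalises $\Gamma$, preserves the subspaces above, and fixes their normal vectors. Its fixed set is a copy of $\Hy^4$ meeting $U$ in a plane.

Bergeron, Haglund and Wise \cite{BHW} proved that every convex cocompact subgroup $H\le\Gamma$ is separable. By Scott's criterion \cite{Sc}, any compact subset of $\Hy^n/H$ then embeds in $\Hy^n/\Gamma'$ for some finite index subgroup $\Gamma'\le\Gamma$ containing $H$. If $F$ normalises $H$, then intersecting conjugates allows one to assume that $F$ normalises $\Gamma'$.

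\begin{lem}\label{lem:cover}
Given $w>0$, there is a finite index subgroup $A\le\Stab_\Gamma(V)$ containing $C$, and for each $\theta$ a finite index subgroup $\Gamma_\theta\le\Gamma$ with $\Stab_{\Gamma_\theta}(V)=A$, all normalised by $F$, such that:
\begin{enumerate}
\item $V$ and $B_\theta$ project to embedded hypersurfaces $V_0=V/A$ and $B_0$ in $\Hy^n/\Gamma_\theta$, which meet exactly in $Q$;
\item two distinct lifts of these hypersurfaces are at distance at least $w$, unless they form a translate of the pair $\{V,B_\theta\}$.
\end{enumerate}
\end{lem}

The point is that $V_0$ does not depend on $\theta$.

\begin{proof}
The argument is the usual one for virtual amalgams; compare \cite{BC}. Let $w_1$ be large. Since $C$ is separable, there are finite index subgroups $A\le\Stab_\Gamma(V)$ and $B\le\Stab_\Gamma(B_\theta)$, containing $C$ and normalised by $F$, such that $Q$ has an embedded collar of width $w_1$ in both $V/A$ and $B_\theta/B$. The group $A$ is chosen once for all $\theta$. Glue these two manifolds along $Q$ to obtain a complex $Y$. Its universal cover $\widetilde Y$ is a tree of hyperplanes, and develops into $\Hy^n$.

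A geodesic of $\widetilde Y$ develops to a piecewise geodesic. At a corner, the component of the velocity tangent to the lift of $Q$ is unchanged, so the angle there is at least $\theta>\pi/4$. Consecutive corners are at least $2w_1$ apart. There is a universal constant $\kappa$ such that, for large $w_1$, the distance between the ends of such a path is at least its length minus $\kappa$ times the number of corners. Hence, for large $w_1$, the developing map is an injective quasi-isometric embedding, and hyperplanes which are not adjacent in the tree are at distance at least $w$.

Thus $H=\langle A,B\rangle\cong A*_CB$ is convex cocompact. It is normalised by $F$. Choose $\Gamma_\theta\ge H$ so that the $w$--neighbourhood of $Y$ in $\Hy^n/H$ embeds in $\Hy^n/\Gamma_\theta$. Elements of $\Gamma_\theta\setminus H$ move $\widetilde Y$ a distance at least $2w$ off itself, and the assertions follow.
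\end{proof}

Cut $V_0$ along $Q$, and let $V_+$ be the component containing the side $x_{n-1}>0$. Its boundary consists of one or two copies of $Q$. Let $\Sigma$ be its double, a closed hyperbolic manifold independent of $\theta$. Cut $\Hy^n/\Gamma_\theta$ along $B_0$, and let $M_\theta$ be the double of the component containing $V_+$. This is a closed hyperbolic manifold containing $\Sigma$, and $F$ acts on the pair.

The hypersurface $\Sigma$ is co-oriented by the direction of increasing $x_n$. It is totally geodesic except along $\partial V_+$, whose components are termed \emph{creases}. At each crease the angle on the positive side is $2\theta$ or $2\pi-2\theta$, and which of these occurs does not depend on $\theta$.

\begin{lem}\label{lem:double}
If $w>2R$, then $M_\theta$ has injectivity radius greater than $R$. In its universal cover, distinct lifts of $\Sigma$ are at distance at least $w$, and so are distinct lifts of creases.
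\end{lem}

\begin{proof}
Call the lifts of the doubling locus \emph{walls}. They are at least $w$ apart. A closed geodesic either lies in one half of $M_\theta$ or lifts to a line crossing two walls within one period. This gives the first claim.

A geodesic segment of length less than $w$ crosses at most one wall. Suppose that its ends lie on lifts of $\Sigma$, and fold it into one of the convex regions bounded by walls. By Lemma~\ref{lem:cover}, the folded ends lie on a single lift of $V_0$, and this lift meets the wall that was crossed, if there is one. So the two ends lie on the same lift of $\Sigma$. Finally, distinct lifts of creases lie either in distinct walls, or in one wall and in distinct lifts of $V_0$.
\end{proof}


\section{The exchange construction}\label{sec:exchange}

Let $N=N(\theta,\theta')$ be the exchange of $M_\theta$ and $M_{\theta'}$ along $\Sigma$. It is a hyperbolic cone manifold on which $F$ acts by isometries. Its singular set consists of at most four copies of $Q$, with cone angles $2\pi\pm2(\theta-\theta')$. Each has an embedded tube of radius $w/2$ with trivial normal bundle.

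The following form of the implicit function theorem is standard (see \cite{HJ}). A proof is included because the linear estimate is needed.

\begin{lem}\label{lem:einstein}
There are $\kappa_0,K>0$ with the following property. Let $(X,g)$ be a closed $4$--manifold of injectivity radius at least $1/2$, whose curvature tensor is within $\kappa_0$ in the $C^3$ norm of that of constant curvature $-1$. Put $E=\Ric(g)+3g$, and suppose that $e=\|E\|_{C^{0,1/2}}+\|E\|_{L^2}\le\kappa_0$. Then there is a metric $g'$ with $\Ric(g')=-3g'$ and $\|g'-g\|_{C^2}\le Ke$.
\end{lem}

\begin{proof}
Let $\beta_g=\delta_g+\frac12d\tr_g$ be the Bianchi operator, and put
\[\Phi(h)=\Ric(g+h)+3(g+h)+\delta^*_{g+h}\beta_g(h).\]
If $\Phi(h)=0$ and $g+h$ has negative Ricci curvature, then $g+h$ is Einstein with constant $-3$ (see \cite[Chapter I]{Bi}). One has $\Phi(0)=E$, and the derivative of $\Phi$ at $0$ is the self-adjoint operator
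\[\mathcal Lh=\tfrac12\nabla^*\nabla h-h+(\tr h)g+O(\kappa_0|h|).\]
For trace-free $h$, the Weitzenb\"ock formula used by Koiso \cite{Ko} gives $\|\nabla h\|_{L^2}^2\ge(4-O(\kappa_0))\|h\|_{L^2}^2$. On multiples of $g$, the terms of order zero are positive. Hence $\langle\mathcal Lh,h\rangle_{L^2}\ge\frac12\|h\|^2_{L^2}$ for all $h$ when $\kappa_0$ is small.

Together with the interior elliptic estimates, this shows that
\[\mathcal L\colon C^{2,1/2}\cap W^{2,2}\longrightarrow C^{0,1/2}\cap L^2\]
has an inverse bounded by a universal constant, where each intersection carries the sum of the two norms. In these norms, the remainder $\Phi(h)-E-\mathcal Lh$ has Lipschitz constant $O(r)$ on the ball of small radius $r$. The contraction mapping theorem gives a zero of $\Phi$ of norm at most $Ke$.
\end{proof}

\begin{pro}\label{pro:nothyp}
There are $w_0,\eta_0>0$, depending only on $Q$ and the action of $F$ on it, such that if $w\ge w_0$ and $0<|\theta-\theta'|<\eta_0$, then $\pi_1(N)$ is not the fundamental group of a closed hyperbolic $n$--manifold.
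\end{pro}

\begin{proof}
Put $\eta=|\theta-\theta'|$. In the tube about a singular component of angle $\alpha$, the cone metric is
\begin{equation}\label{eq:model}
\frac{dr^2}{u(r)}+u(r)\,d\phi^2+r^2g_Q,\qquad \phi\in\R/\alpha\Z,
\end{equation}
where $u(r)=r^2-1$ and $r$ is the hyperbolic cosine of the distance to the core. Fix a smooth function $\chi$ which equals $1$ on $(0,1/2]$ and $0$ on $[1,\infty)$. Let $\rho\ge4$ be a constant to be chosen, and take $w_0$ with $\cosh(w_0/2)>\rho$. Replace $u$ by
\[u(r)=r^2-1+\chi(r/\rho)\,\frac ar,\qquad r\ge r_0,\]
where $r_0$ is the number near $1$ with $3r_0-1/r_0=4\pi/\alpha$, and $a=r_0-r_0^3$. Then $u(r_0)=0$ and $u'(r_0)=4\pi/\alpha$, so the metric closes up smoothly. Moreover $|a|$ lies between two positive universal multiples of $\eta$. Doing this in every tube gives a smooth $F$--invariant metric $g$ on $N$.

The curvature operator of \eqref{eq:model} is diagonal in an adapted frame. The sectional curvatures are $-u''/2$ for the normal plane, $-u'/2r$ for mixed planes, and $-(1+u)/r^2$ for planes tangent to $Q$. Where $\chi=1$, these are
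\begin{equation}\label{eq:curv}
-1-\frac a{r^3},\qquad-1+\frac a{2r^3},\qquad-1-\frac a{r^3}.
\end{equation}
Everywhere, the curvature is within $O(\eta)$ of $-1$ in the $C^3$ norm. For small $\eta$, each ball of radius $2$ is nearly isometric to a ball in $M_\theta$ or $M_{\theta'}$. Hence $g$ is negatively curved, with injectivity radius at least $1/2$.

Choose a base point on a core which is fixed by $F$ and comes from $U\cap\Hy^4$. Let $X$ be the component of the fixed set of $F$ containing it. This is a closed totally geodesic $4$--manifold. It meets the tubes in the four-dimensional version of \eqref{eq:model}, over surfaces whose total area is bounded in terms of $Q$ and $F$. Since geodesic loops are unique in their based homotopy classes, $\pi_1(X)$ is the subgroup of $\pi_1(N)$ fixed by $F$.

By \eqref{eq:curv}, the tensor $E=\Ric(g|_X)+3g|_X$ vanishes outside the shells $\rho/2\le r\le\rho$. There it has size $O(\eta\rho^{-3})$ in the $C^1$ norm, and the shells have volume $O(\rho^3)$. So $e=O(\eta\rho^{-3/2})$, where the constants are independent of $\rho$, $w$, $\theta$ and $\theta'$. For small $\eta$, Lemma~\ref{lem:einstein} gives an Einstein metric $g'$ on $X$ whose curvature is within $O(\eta\rho^{-3/2})$ of that of $g|_X$. At the base point, $g|_X$ has a sectional curvature differing from $-1$ by a definite multiple of $\eta$. Now fix $\rho$ large. Then $g'$ does not have constant curvature, so its Weyl tensor $\mathcal W$ is not identically zero.

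Suppose that $\pi_1(N)$ is a cocompact lattice in the isometry group of $\Hy^n$. By Mostow rigidity, the action of $F$ on $\pi_1(N)$ is given by conjugation by a finite group of isometries. The fixed subgroup acts freely and cocompactly on the fixed subspace of this finite group. Hence the aspherical manifold $X$ is homotopy equivalent to a closed hyperbolic manifold $Z$, which must have dimension four. After passing to double covers, both may be assumed orientable.

The theorem of Besson, Courtois and Gallot \cite{BCG}, together with Bishop's inequality, states that a closed $4$--manifold with $\Ric\ge-3$ which maps with degree one to $Z$ has volume at least $\vol(Z)$. On the other hand, the Gauss--Bonnet formula and $\chi(X)=\chi(Z)$ give
\[6\vol(X,g')+\int_X|\mathcal W|^2=8\pi^2\chi(X)=6\vol(Z).\]
Thus $\mathcal W=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exchange}]
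Take $w>\max\{w_0,2R,2W+4\}$. Restrict $\theta$ to an interval $(\pi/2-\beta,\pi/2)$ with $\beta<\eta_0$; infinitely many values remain. If $\beta$ is small, the creases can be rounded off within distance one, in a uniform way, to give an isotopic copy of $\Sigma$ with principal curvatures in $[-1/2,1/2]$. Such a hypersurface is $\pi_1$--injective, and the normal exponential map of each of its lifts is a diffeomorphism onto $\Hy^n$ (see \cite{ES}). By Lemma~\ref{lem:double}, the normal exponential map embeds $\Sigma\times[-W,W]$ in $M_\theta$. Call it $c_\theta$. The bound on the principal curvatures gives (1), and Proposition~\ref{pro:nothyp} gives (2).
\end{proof}


\section{Labelled triangulations}\label{sec:labels}

This section prepares the proof of Theorem~\ref{thm:exist}. Fix $n\ge3$ and $R>0$, and let $M$ range over the closed hyperbolic $n$--manifolds of injectivity radius greater than $R$. Breslin \cite{Br} proved that each such $M$ has a geodesic triangulation $T$ whose simplices are bi-Lipschitz to the standard simplex, with a constant depending only on $n$ and $R$. After two barycentric subdivisions, $T$ is a flag simplicial complex. Its valence is uniformly bounded. So there is $m=m(n,R)$ such that the vertices of $T$ can be coloured by $1,\dots,m$, with no colour repeated in the closed star of a vertex.

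Let $T_N$ be the $N$th edgewise subdivision of $T$, which is defined as follows \cite{Fr}. A point $x$ has coordinates $y_1(x),\dots,y_m(x)\ge0$ with sum $N$, namely $N$ times its barycentric coordinates, indexed by colour. On a simplex with colours $c_0<\dots<c_n$, the functions $z_i=y_{c_0}+\dots+y_{c_{i-1}}$ give an identification with $\{0\le z_1\le\dots\le z_n\le N\}$. This is cut along the hyperplanes $z_i\in\Z$ and $z_i-z_j\in\Z$. Barycentric coordinates are taken projectively in the hyperboloid model, so $T_N$ is again geodesic. The \emph{support} of a vertex $x$ of $T_N$ is the set of colours $c$ with $y_c(x)>0$.

A \emph{rule} is a finite set of vertex stars whose vertices carry labels, with no label repeated within a star. A labelled triangulation \emph{obeys} the rule if each of its vertex stars is isomorphic to one in the set.

\begin{pro}\label{pro:rule}
There is a rule such that:
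\begin{enumerate}
\item for each $M$ and all large $N$, the triangulation $T_N$ has a labelling which obeys the rule;
\item every closed connected triangulated $n$--manifold with a labelling which obeys the rule admits a hyperbolic metric.
\end{enumerate}
\end{pro}

\begin{proof}
Call a finite coloured flag complex $\mathcal K$ \emph{certified} if it has edge lengths for which every vertex star can be realised in $\Hy^n$ as a geodesically triangulated neighbourhood of its centre. Then $\mathcal K$ is a closed hyperbolic manifold. The condition is a first order sentence about real numbers, and so is decidable by Tarski's theorem. The complex $T$ is certified.

The label of a vertex $x$ of $T_N$ has three layers, each with values in a fixed finite set.

The first layer records the support of $x$ and the vector $y(x)$ modulo $3$. The coordinates of adjacent vertices differ by $0$ or $\pm1$. So this layer determines these differences, and it distinguishes the vertices of any star.

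For the second layer, fix a set of Wang tiles which tiles the plane but has no doubly periodic tiling \cite{Be}, and fix one tiling. A vertex in the interior of an $n$--simplex of $T$ records the Wang tile at position $(z_1,z_2)$.

The third layer writes a word along each edge $e$ of $T$, with one letter at each interior vertex. The word consists of blanks, a start symbol, a code for the pair $(T,e)$, an end symbol, and more blanks. This format is enforced by conditions on adjacent letters and on the two extreme ones. The start symbol is placed near the middle of the edge, at the same position for all edges.

The third layer also records a computation in each triangle $\{0\le z_1\le z_2\le N\}$ of $T$; a vertex lying in several triangles has an entry for each. The words on the sides $z_1=0$ and $z_2=N$ are copied to the diagonal along the lines $z_2=\text{const}$ and $z_1=\text{const}$. The three start symbols are required to coincide there. The diagonal then serves as the initial tape of a Turing machine, with the head at the start symbol. The point $(t,t+s)$ records the tape cells $t-1$, $t$ and $t+1$ at time $s$, so that correctness of the run is a condition on adjacent vertices. The head may not reach the other two sides without having accepted. The machine, which depends on the three colours of the triangle, accepts if and only if the three words code the same certified complex, together with three edges forming a triangle in it, coloured in the same way as the three sides. For large $N$, there is room for an accepting run in every triangle.

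Let the rule consist of all labelled stars which occur in these labellings, for all $M$ and all large $N$. It is finite, and (1) holds.

Now let $X$ be as in (2). The \emph{colour set} of a simplex of $X$ is the union of the supports of its vertices. Cut $X$ along the facets whose colour sets have only $n$ elements, and call the resulting pieces \emph{blocks}. All $n$--simplices of a block have the same colour set, of size $n+1$. The first layer gives the block a flat structure with translational holonomy, locally modelled on intersections of half-spaces $\{y_c\ge\text{const}\}$.

The universal cover of a block is therefore a convex polyhedron in $\R^n$ with at most one facet for each of the $n+1$ colours, on which a group of translations acts cocompactly. If some but not all of these facets occur, the polyhedron is the product of an orthant and a subspace, and has no such action. If none occurs, the block is a torus, and the second layer gives a doubly periodic Wang tiling. So every block is a simplex with an edgewise subdivision.

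The stars of vertices in the facets of blocks show that blocks are glued along entire facets, respecting colours. Hence $X$ is an edgewise subdivision of a coloured triangulation $T'$. The stars of vertices whose support is a single colour show that no colour is repeated in a vertex star of $T'$. In particular $T'$ is simplicial.

By the third layer, every edge of $T'$ carries a code for a certified complex and one of its edges. The complex is the same for the three sides of a triangle, and hence is the same complex $\mathcal K$ throughout. Given a vertex $v$ of $T'$, choose an edge at $v$, and let $f(v)$ be the end of the corresponding edge of $\mathcal K$ which has the colour of $v$. This is independent of the choice, since the link of $v$ is connected and the machine accepts in every triangle. The map $f$ takes edges to edges, so it is simplicial because $\mathcal K$ is flag. It preserves colours, so it is injective on stars. A locally injective map between closed $n$--manifolds is a covering of its image. Thus $X$ covers a hyperbolic manifold.
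\end{proof}

Edge lengths can encode labels, but they cannot prevent a tile from being glued to its own mirror image. The cone angles will be used for this. Call a codimension two simplex a \emph{ridge}. A ridge with dihedral angles $\vartheta_1,\dots,\vartheta_k$, in cyclic order, is \emph{$\gamma$--generic} if
\[\Bigl|\sum b_i\vartheta_i-2\pi\Bigr|\ge\gamma\]
for every vector $b$ of non-negative integers other than $(1,\dots,1)$. Scale the metric of $M$ by $N$. The simplices of $T_N$ then have size and shape bounded in terms of $n$ and $R$, and they are nearly Euclidean for large $N$. The next lemma is a variant of Thurston's jiggling argument \cite{Th}.

\begin{lem}\label{lem:jiggle}
There is $\gamma=\gamma(n,R)\in(0,1)$ such that the vertices of $T_N$ can be moved to make every ridge $\gamma$--generic, while keeping uniform bounds on the size and shape of the simplices.
\end{lem}

\begin{proof}
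The dihedral angles are bounded below, so only boundedly many vectors $b$ need to be considered at each ridge. Constant vectors cause no difficulty, since $\sum\vartheta_i=2\pi$. Otherwise $b_i\ne b_{i+1}$ for some $i$. Assign the function $\sum b_j\vartheta_j-2\pi$ to the vertex $v$ which, together with the ridge, spans the facet between the $i$th and $(i+1)$st simplices. Moving $v$ changes $\vartheta_i$ and $\vartheta_{i+1}$ by opposite amounts and leaves the other angles at this ridge unchanged. So, as a function of $v$, this quantity has gradient bounded away from zero and bounded second derivatives. Boundedly many functions are assigned to each vertex.

Divide the vertices into a bounded number of classes, so that vertices of one class are at least three edges apart. At stage $j$, move each vertex of class $j$ by at most $t_j$, so that all functions assigned to it have absolute value at least $2\gamma_j$. For small $t_j$ and $\gamma_j\ll t_j$ this is possible, because the excluded positions fill only a small fraction of the ball of radius $t_j$. Choose the later $t_i$ so small that the later stages change these values by less than $\gamma_j$. All choices depend only on $n$ and $R$. Take $\gamma=\min\gamma_j$.
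\end{proof}


\section{Proofs of the theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
For each $M$, choose a large $N$. Label $T_N$ as in Proposition~\ref{pro:rule}, and move its vertices as in Lemma~\ref{lem:jiggle}. Round the scaled edge lengths to multiples of a small number $\tau$. The \emph{type} of a vertex is the isomorphism class of its star, together with the labels and the rounded lengths. There are finitely many types, and adjacent vertices have different types. For each type, fix one star of that type as a \emph{model}.

If an edge joins vertices of types $s$ and $s'$, then its rounded length is determined by $\{s,s'\}$. Perturb these lengths by less than $\tau$ to numbers $\ell(s,s')$ which are distinct for distinct pairs. For each set of types $\{s_0,\dots,s_n\}$ occurring on an $n$--simplex, let $\mathcal P$ contain the hyperbolic simplex with edge lengths $\lambda\ell(s_i,s_j)$. Take $\tau$, $\lambda$ and $1/N$ small in terms of $n$ and $R$. Then the dihedral angles of a tile agree, up to a factor between $1-\gamma/100$ and $1+\gamma/100$, with those of the corresponding simplex in any star of type $s_i$. Put $\varepsilon=\gamma/2$. Replacing the simplices of $T_N$ by tiles exhibits $M$ as a $(\mathcal P,\varepsilon)$--assembly.

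Conversely, let $X$ be an assembly. The edge lengths of a tile, or of one of its facets, determine the types of its vertices, since $n\ge3$. So the gluings preserve types, and each vertex $v$ of $X$ has a type and a label. The labels identify each tile at $v$ with a simplex of the model star of that type. Two tiles glued along a facet through $v$ correspond to equal or adjacent simplices.

Consider a ridge of $X$ through $v$. Suppose that the tiles around it correspond $b_i$ times to the $i$th simplex around the ridge of the model. The cone angle lies within $\gamma/2$ of $2\pi$, which forces $|\sum b_i\vartheta_i-2\pi|<\gamma$. By genericity, every $b_i$ equals one. So the link of the ridge maps isomorphically to the link in the model.

Now proceed by induction on the codimension of a face containing $v$. In codimension $j\ge3$, its link is connected and, by the inductive hypothesis, covers the corresponding link in the model. The latter is a sphere of dimension $j-1\ge2$, so the covering is an isomorphism. Hence every labelled vertex star of $X$ is isomorphic to its model. Since labels are not repeated within a star, $X$ is a simplicial complex, and it obeys the rule. By Proposition~\ref{pro:rule}, it admits a hyperbolic metric.
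\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Suppose that $(\mathcal P,\varepsilon)$ is a uniform Lego set with constant $L$. Let $D$ be the largest diameter of a tile, and apply Theorem~\ref{thm:exchange} with $W=LD+2$. For each $\theta$, choose an assembly $X_\theta$ and an $L$--bi-Lipschitz homeomorphism $h_\theta\colon X_\theta\to M_\theta$.

Let $A_\theta\subset X_\theta$ be the union of the closed tiles whose images meet $c_\theta(\Sigma\times[-1,1])$. These images lie in the collar, so there are uniformly Lipschitz embeddings
\[k_\theta=c_\theta^{-1}h_\theta\colon A_\theta\longrightarrow\Sigma\times(-W,W).\]
The collars have bounded volume, so the number of tiles in $A_\theta$ is bounded. After passing to an infinite subfamily, all the $A_\theta$ may be identified, tile by tile and isometrically, with a single complex $A$. By the Arzel\`a--Ascoli theorem, there are $\theta\ne\theta'$ for which $k_\theta$ and $k_{\theta'}$ are as close as desired.

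Put $S=k_\theta^{-1}(\Sigma\times0)$. It has the product neighbourhood $k_\theta^{-1}(\Sigma\times(-1,1))$ in $A$. By invariance of domain, this is open in $X_{\theta'}$ as well as in $X_\theta$. Let $X$ be the exchange of $X_\theta$ and $X_{\theta'}$ along $S$. Every tile meeting $S$ lies in $A$. Its positive part from one copy of $A$ is rejoined to its negative part from the other, and they again form a tile. Thus $X$ is tiled, and near each point its tiling agrees with that of $X_\theta$ or $X_{\theta'}$. So $X$ is a $(\mathcal P,\varepsilon)$--assembly, and therefore admits a hyperbolic metric.

It remains to compute $\pi_1(X)$. Cutting $X_\theta$ along $S$ is the same as cutting $M_\theta$ along $\Sigma\times0$. In the collar of $M_{\theta'}$, the hypersurface $k_{\theta'}(S)$ is a bicollared copy of $\Sigma$, embedded by a map close to the standard inclusion and with the same co-orientation. It therefore separates the two ends of the collar, and its fundamental group maps isomorphically onto that of the collar. By van Kampen's theorem, the fundamental group of the collar is the amalgam of those of the two sides over $\pi_1(S)$. So both sides have fundamental group $\pi_1(S)=\pi_1(\Sigma)$.

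Consequently, cutting $X_{\theta'}$ along $S$ gives the same fundamental groups and peripheral inclusions as cutting $M_{\theta'}$ along $\Sigma\times0$. Hence $\pi_1(X)$ is the fundamental group of the exchange of $M_\theta$ and $M_{\theta'}$. This contradicts Theorem~\ref{thm:exchange}.
\end{proof}


\end{document}
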